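# Critical layers and self-sustained steady states near a linearly stable shear flow of the 3d Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the shear flow of DiPerna and Majda one component of the velocity is carried passively by the others, and Bardos and Titi showed how this transport destroys smoothness. We use the viscous, stationary form of the same mechanism to study the Kolmogorov flow $\sin x_2\,(1,0,1)$ on the cubic torus. This flow is driven by a first eigenfunction of the Stokes operator and is linearly stable at every Reynolds number. By Marchioro's theorem its planar counterpart attracts all solutions. We prove that in three dimensions it is not globally stable: for every sufficiently large Reynolds number there are other smooth steady solutions. They consist of two waves with critical layers, a system of rolls and a streak, which sustain one another. To our knowledge this is the first proof of instability "in the large" for a parallel flow that is linearly stable at all Reynolds numbers.

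**MSC Classification:** 35Q30, 76E05, 76E30, 76F06.

**Keywords:** Kolmogorov flow, subcritical transition, non-uniqueness of steady states, critical layer, vortex–wave interaction.

## 1. Introduction

Since the experiments of Reynolds it has been known that a parallel flow may become turbulent although no infinitesimal disturbance of it grows. Plane Couette flow, for instance, is linearly stable at every Reynolds number [14]. The accepted explanation is that the Navier–Stokes equations possess other steady or recurrent solutions, which never bifurcate from the laminar one. Such solutions were computed by Nagata [13]. Waleffe [17] described the cycle that maintains them, and a formal theory at large Reynolds number is due to Hall, Smith and Sherwin [7, 8].

Rigorous work has mostly gone in the opposite direction, by estimating neighborhoods in which perturbations decay or by following their transient growth (see, e.g., [2, 10]). To prove that some perturbations never decay is the problem of instability "in the large", which Yudovich [18] listed, for Couette and pipe flows, among the main open problems of hydrodynamics. We know of no parallel flow, linearly stable at all Reynolds numbers, for which it has been solved.

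The simplest test case is the Kolmogorov flow of largest wavelength. In two dimensions it is Marchioro's example of absence of turbulence at any Reynolds number [11]. Here we show that his theorem fails in three dimensions.

We work on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with velocity fields of mean zero, and consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\nu\sin x_2\,e,\qquad \operatorname{div}u=0,\qquad e=(1,0,1). \tag{1}$$
The Reynolds number is $1/\nu$, and the force belongs to the first eigenspace of the Stokes operator. We write $y=x_2$, $z=x_1-x_3$ and $\partial_e=\partial_1+\partial_3$, and we denote the Leray projection by $\mathbb P$. The laminar solution and the operator obtained by linearizing about it are
$$U=\sin y\,e,\qquad Lw=-\nu\Delta w+\sin y\,\partial_ew+w_2\cos y\,e. \tag{2}$$

**Definition 1.** The flow $U$ is *linearly stable* if all eigenvalues of $-\mathbb PL$ on divergence free fields of mean zero have negative real part. It is *globally stable* if every Leray solution of (1) converges to $U$ in $L^2$ as $t\to\infty$.

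**Theorem 2.** *(i) For every $\nu>0$ the flow $U$ is linearly stable. All eigenvalues of $-\mathbb PL$ have real part at most $-\nu$.*

*(ii) There is $\nu_0>0$ such that for every $\nu\in(0,\nu_0]$ equation (1) has a smooth steady solution $u\ne U$. In particular, $U$ is not globally stable. This solution has the form*
$$u=U+s(y,z)\,e+r(y,z)+W(x),$$
*where $r\cdot e=0$ and $W$ has zero average along $e$. With constants independent of $\nu$,*
$$\|s\|_{L^2}\asymp\nu,\qquad \|r\|_{L^2}\asymp\nu^2,\qquad \|W\|_{L^2}\asymp\nu^{3/2},\qquad \|u-U\|_{H^1}\asymp\nu. \tag{3}$$

The construction starts from the shear flow
$$u(x,t)=\big(u_1(x_2),\,0,\,u_3(x_1-tu_1(x_2))\big) \tag{4}$$
of DiPerna and Majda [5]. Bardos and Titi [1] exploited the fact that its third component is merely transported, and can become much less regular than the data without acting back on the flow.

We use this observation twice. A planar wave superposed on $U$ carries a passive component, which becomes singular, as $\nu\to0$, on the planes where $U$ vanishes. Two such waves, with perpendicular wave vectors, exert a large Reynolds stress on these planes, and the stress drives rolls $r$. The component along $e$ is in turn passive for the rolls, and is deformed into a streak $s$. This is the lift-up effect [6].

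The main point is that the streak acts on the waves with the sign needed to compensate their viscous damping. The cycle of waves, rolls and streaks is that of [7, 8, 17], and the use of a pair of oblique waves goes back to [15]. Our contribution is a configuration in which the cycle can be computed explicitly and closed rigorously.

## 2. Linear stability of the Kolmogorov flow

The following facts situate Theorem 2. None of them is needed in its proof.

1. The planar flow $(\sin x_2,0)$ becomes unstable at large Reynolds number only if the period in $x_1$ exceeds $2\pi$ [12, 9]. On the square torus it attracts all solutions [9, 11]. For a solution of (1) independent of $x_3$, the third component obeys an advection–diffusion equation. Hence all solutions independent of $x_3$, and likewise of $x_1$, converge to $U$.

2. On the square torus the inviscid linearization has the neutral mode $(0,\sin x_1)$. Coti Zelati, Elgindi and Widmayer [4] used it to construct steady planar Euler flows near the Kolmogorov flow. By the previous item there are no such steady states with viscosity.

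3. In three dimensions, Li, Wei and Zhang [10] proved stability under perturbations of size $c\nu^{7/4}$, on boxes that are shorter in the direction of the flow. On the cubic torus, with the force along a coordinate axis, van Veen and Goto [16] found non-laminar states numerically.

The argument for part (i) is the classical one.

**Proof of Theorem 2(i).** The operator $\mathcal CF=\Delta F_2-\partial_y\operatorname{div}F$ annihilates gradients. If $\operatorname{div}w=0$, then
$$\operatorname{div}Lw=2\cos y\,\partial_ew_2,\qquad \mathcal CLw=\sin y\,\partial_e(\Delta+1)w_2-\nu\Delta^2w_2. \tag{5}$$
Suppose that $\zeta w+\mathbb PLw=0$ with $\operatorname{Re}\zeta>-\nu$. Apply $\mathcal C$, take the scalar product with $(\Delta+1)w_2$, and keep the real part. This gives
$$\sum_{\xi\in\mathbb Z^3\setminus\{0\}}|\xi|^2(|\xi|^2-1)(\operatorname{Re}\zeta+\nu|\xi|^2)\,|\widehat{w_2}(\xi)|^2=0 .$$
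Thus $(\Delta+1)w_2=0$. The equation then reduces to $(\zeta+\nu)w_2=0$, so $w_2=0$. The energy identity now reads $\operatorname{Re}\zeta\,\|w\|_{L^2}^2+\nu\|\nabla w\|_{L^2}^2=0$, and Poincaré's inequality gives $w=0$. ∎

## 3. Loss of smoothness in the critical layer

From now on $\nu$ is small, and
$$\delta=\nu^{1/3},\qquad \rho=\delta+|\sin y|.$$
Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\nu$ or on the Fourier mode. For a function of $y$ we let $[f]$ be its mean and $f^*$ its complex conjugate. Lebesgue norms in $y$ refer to the normalized measure.

For $f=\sum_{k\in\mathbb Z^2}f^k(y)e^{i(k_1x_1+k_3x_3)}$ we put
$$\|f\|_j=\sum_k\big\|(1+|k|^2-\partial_y^2)^{j/2}f^k\big\|_{L^2},\qquad \|f\|=\|f\|_0,\qquad \|f\|_\infty=\sum_k\|f^k\|_{L^\infty}.$$
The space $\mathcal H^j$ defined by $\|\cdot\|_j$ is contained in $H^j(\mathbb T^3)$, and $\mathcal H^{j+1}$ embeds compactly in $\mathcal H^j$. The projection $\mathbb P$ is bounded on $\mathcal H^j$. For functions of $y$ alone these are the usual Sobolev norms. The one-dimensional inequalities, summed over $k$, give
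$$\|fg\|\le\|f\|_\infty\|g\|,\quad \|f\|_\infty^2\lesssim\|f\|\|f\|_1,\quad \|f\|_1^2\le\|f\|\|f\|_2,\quad \|fg\|_1\lesssim\|f\|_1\|g\|_1. \tag{6}$$
If $f$ vanishes at $y=0$ and $y=\pi$, Hardy's inequality gives
$$\|f/\sin y\|_j\lesssim\|f\|_{j+1},\qquad j=0,2. \tag{7}$$

Transport by $\sin y$, with diffusion, is governed by an operator of Airy type. Estimates like the next ones are familiar in the theory of enhanced dissipation (see, e.g., [3, 10]).

**Lemma 3.** *Let $m\in\mathbb Z\setminus\{0\}$, $\lambda\ge1$ and $\mathcal A=im\sin y+\nu(\lambda-\partial_y^2)$. Then $\mathcal A:H^2\to L^2$ is invertible. Uniformly in $m$ and $\lambda$, the function $f=\mathcal A^{-1}g$ satisfies*
$$\|\rho f\|+\|m\sin y\,f\|+\nu\|(\lambda-\partial_y^2)f\|\lesssim\|g\|, \tag{8}$$
$$\delta^{1/2}\|f\|+\delta^{3/2}\|f'\|\lesssim\|g\|_1. \tag{9}$$

**Proof.** Invertibility follows from coercivity. Take first $m=1$ and $\|g\|=1$, and set
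$$N=\delta\|f\|,\qquad S=\|\sin y\,f\|,\qquad D=\delta^2\|f'\|.$$
The real part of $[f^*\mathcal Af]$ gives $D^2\le N$. Expanding $\|\mathcal Af\|^2$ and integrating the cross term by parts gives
$$S^2+\nu^2\|(\lambda-\partial_y^2)f\|^2\le1+2ND.$$
An integration by parts in $[\cos y\,(\sin y)'|f|^2]$ gives $\|f\|^2\le2S^2+2S\|f'\|$. Hence
$$N^2\le3S^2+D^2\le3+6N^{3/2}+N,$$
so $N$, $D$ and $S$ are bounded.

For general $m$, divide the equation by $|m|$, and conjugate it if $m<0$. With $d=\delta|m|^{-1/3}$ we obtain
$$|m|\,\|(d+|\sin y|)f\|+\nu\|(\lambda-\partial_y^2)f\|\lesssim\|g\|.$$
This contains (8), because $|m|d\ge\delta$.

By Cauchy–Schwarz it also gives $\|f\|_{L^1}\lesssim|m|^{-1}d^{-1/2}\|g\|$. The operator $\mathcal A$ is its own transpose for the bilinear pairing $[fg]$, so by duality $\|f\|\lesssim|m|^{-1}d^{-1/2}\|g\|_\infty$. Finally $\mathcal Af'=g'-im\cos y\,f$, and therefore
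$$\|f'\|\lesssim(|m|d)^{-1}\big(\|g'\|+|m|\,\|f\|\big)\lesssim|m|^{-1}d^{-3/2}\|g\|_1.$$
These two bounds imply (9). ∎

Define two periodic profiles by
$$i\sin y\,\theta+\nu(\theta-\theta'')=-\cos y,\qquad i\sin y\,\chi+\nu(2\chi-\chi'')=1. \tag{10}$$
The function $-\theta e^{ix_1}$ is the time integral of the solution of $\partial_tf+\sin y\,\partial_1f=\nu\Delta f$ with datum $\cos y\,e^{ix_1}$. For $\nu=0$ this solution is $\cos y\,e^{i(x_1-t\sin y)}$, as in (4), and its time integral is singular at $y=0,\pi$.

By uniqueness, $\theta(-y)=\theta(y)^*$ and $\chi(-y)=\chi(y)^*$. Likewise $\theta(\pi-y)=-\theta(y)$ and $\chi(\pi-y)=\chi(y)$.

**Lemma 4.** *Let $f$ stand for $\theta$ or $\chi$.*

*(a) $\|f\|_j\lesssim\delta^{-j-1/2}$ and $\|f^{(j)}\|_\infty\lesssim\delta^{-j-1}$ for each $j\ge0$.*

*(b) $\|\sin y\,f\|_\infty\lesssim1$, $\ \|\sin y\,f\|_1+\|\sin y\,f'\|\lesssim\delta^{-1/2}$, and $\|\sin y\,f'\|_\infty\lesssim\delta^{-1}$.*

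*(c) $\|\theta+\chi\cos y\|\lesssim\delta^{3/2}$ and $\|\theta+\chi\cos y\|_2\lesssim\delta^{-1/2}$.*

*(d) The mean $[\chi]$ is real, and $c_0\le[\chi]\le C_0$ for two positive constants. Moreover $|[\chi\Psi]|\lesssim\|\Psi\|_1$ for all $\Psi\in H^1$.*

*(e) $\|\theta\|^2\asymp\delta^{-1}$. As $\nu\to0$,*
$$\frac{|\theta|^2}{\|\theta\|^2}\longrightarrow\Xi:=1+2\sum_{j\ge1}\cos2jy\quad\text{in }H^{-1}.$$

**Proof.** (a) The case $j=0$ of the first bound follows from (9). Differentiating (10) $j$ times and using (8) gives $\|f^{(j)}\|\lesssim\delta^{-1}(1+\|f\|_{j-1})$. The uniform bounds follow from (6).

(b) Solve (10) for $\sin y\,f$ and use (a).

(c) The function $\vartheta=\theta+\chi\cos y$ satisfies $i\sin y\,\vartheta+\nu(\vartheta-\vartheta'')=2\nu\sin y\,\chi'$. Apply (8) and (b).

(d) The mean is real by symmetry. Multiplying the equation for $\chi$ by $\chi^*$ gives $[\chi]=\nu(\|\chi'\|^2+2\|\chi\|^2)$, which is bounded by (a).

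For the lower bound let $\psi(y)=\psi_0(y/\delta)$, where $\psi_0\in C_c^\infty(-1,1)$ is even and has integral $1$. Then $i\sin y\,\psi-\nu\psi''=\Phi'$, with $\Phi$ supported in $[-\delta,\delta]$ and $|\Phi|\lesssim\delta^2$. Testing (10) with $\psi$ gives
$$\delta=-\int\chi'\Phi\,dy+2\nu\int\chi\psi\,dy\lesssim\delta^{5/2}\|\chi'\|+\nu .$$
Thus $\|\chi'\|\gtrsim\delta^{-3/2}$, and so $[\chi]\gtrsim1$.

By (7), any $\Psi\in H^1$ can be written as $a_0+a_1\cos y+q\sin y$, with $|a_0|+|a_1|+\|q\|\lesssim\|\Psi\|_1$. Since $[\chi\cos y]=0$ by symmetry, the last assertion follows from (b).

(e) We have $\|\chi\|\ge\|\chi'\|^2/\|\chi''\|\gtrsim\delta^{-1/2}$. By (b) and (c) the same lower bound holds for $\|\theta\|$.

The function $|\theta|^2/\|\theta\|^2$ is $\pi$-periodic, and its Fourier coefficients are bounded by $1$. Since $|e^{2ijy}-1|\le2|j||\sin y|$, its coefficient of index $2j$ differs from $1$ by at most $2|j|\,\|\sin y\,\theta\|/\|\theta\|\lesssim|j|\delta^{1/2}$. Dominated convergence finishes the proof. ∎

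With $e_1,e_2,e_3$ the standard basis, the two waves are the two terms of
$$W_0=\operatorname{Im}\big((e_2+\theta e_3)e^{ix_1}\big)+\operatorname{Im}\big((e_2+\theta e_1)e^{ix_3}\big). \tag{11}$$
Each is divergence free, and has its singular component in the direction on which it does not depend. From (10),
$$L\big((e_2+\theta e_3)e^{ix_1}\big)=\nu e_2e^{ix_1}+\nabla(-i\cos y\,e^{ix_1}).$$
Consequently
$$\mathbb PLW_0=\nu b,\qquad b=(\sin x_1+\sin x_3)\,e_2. \tag{12}$$

## 4. The linearized problem for the waves

Let $J$ exchange the first and third coordinates. A real vector field is called *symmetric* if $F(-x)=-F(x)$ and $F(Jx)=JF(x)$. Let $\langle F\rangle$ denote the average along $e$, that is, the projection on the modes with $k_1+k_3=0$. A symmetric field with $\langle F\rangle=0$ will be called a *wave*.

Both $W_0$ and $b$ are waves. Symmetry is preserved by $L$, $\mathbb P$, $\langle\cdot\rangle$ and $(u,v)\mapsto u\cdot\nabla v$.

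We measure waves in the norm
$$\|w\|_X=\|w_2\|+\|\rho w\|+\|\sin y\,\partial_ew\|+\nu\|w\|_2 .$$
The obstruction to inverting $\mathbb PL$ with good bounds is the functional
$$\ell(F)=2i\,\big[\chi\,\big(F_2^{(1,0)}+i\partial_yF_1^{(1,0)}\big)\big].$$
It satisfies $\ell(b)=[\chi]$. By Lemma 4(a), after an integration by parts,
$$|\ell(F)|\lesssim\delta^{-3/2}\|F^{(1,0)}\|. \tag{13}$$

**Lemma 5.** *For every wave $F\in\mathcal H^0$ there is a unique pair $(w,\mu)$, consisting of a divergence free wave $w\in\mathcal H^2$ and a real number $\mu$, such that*
$$\mathbb P(Lw+F)=\mu b,\qquad \int_{\mathbb T^3}w\cdot b\,dx=0.$$
*It satisfies*
$$\|w\|_X+|\mu|\lesssim\min\big(\delta^{-3/2}\|F\|,\ \delta^{-1/2}\|F\|_1\big), \tag{14}$$
$$\big|\mu[\chi]-\ell(F)\big|\lesssim\delta^{5/2}\|w\|_X. \tag{15}$$

**Proof.** Fix a mode $k$ with $m=k_1+k_3\ne0$, and drop the superscript $k$. If $|k|=1$, we put a term $\mu_ke_2$, with $\mu_k\in\mathbb C$, on the right-hand side and impose $[w_2]=0$. Otherwise we set $\mu_k=0$. This problem is Fredholm of index zero, so it is enough to prove a priori estimates. Let
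$$M=\min\big(\delta^{-3/2}\|F\|,\ \delta^{-1/2}(|k|\|F\|+\|F'\|)\big).$$

*The second component.* Put $v=w_2$ and $\phi=v''-(|k|^2-1)v$. By (5),
$$\mathcal A\phi=\nu v+G-\mu_k,\qquad G=|k|^2F_2+i(k_1F_1+k_3F_3)', \tag{16}$$
where $\mathcal A$ is the operator of Lemma 3 with $\lambda=|k|^2+1$.

Given $\psi\in L^2$, solve $\Psi''-(|k|^2-1)\Psi=\psi$ and let $f=\mathcal A^{-1}\Psi$. When $|k|=1$ we may assume, by conjugation, that $m=1$, so that $\mathcal A\chi=1$. In this case it suffices to take $[\psi]=0$, and we choose the additive constant in $\Psi$ so that $[f]=[\chi\Psi]=0$. Lemma 4(d) shows that this constant is $O(\|\psi\|)$.

In all cases $|k|^2\|\Psi\|+|k|\|\Psi\|_1\lesssim\|\psi\|$. Lemma 3 therefore gives
$$|k|^2\|f\|\lesssim\delta^{-1}\|\psi\|,\qquad |k|\|f\|\lesssim\delta^{-1/2}\|\psi\|,\qquad |k|\|f'\|\lesssim\delta^{-3/2}\|\psi\|.$$
Now $[v\psi]=[\phi\Psi]=[(\nu v+G)f]$. Estimating $[Gf]$ with and without an integration by parts, we get
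$$|[v\psi]|\lesssim(\delta^{5/2}\|v\|+M)\|\psi\|.$$
Hence $\|v\|\lesssim M$.

*The multiplier.* If $|k|=1$ and $m=1$, pair (16) with $\chi$. Since $[\phi]=0$,
$$\mu_k[\chi]=[\chi G]+\nu[\chi v]. \tag{17}$$
By Lemma 4(a) and (d), $|\mu_k|\lesssim M$.

*The whole field.* We have
$$im\sin y\,w+\nu(|k|^2-\partial_y^2)w=-F+\mu_ke_2-v\cos y\,e-\nabla p.$$
By (5) the pressure solves $-\Delta p=\operatorname{div}F+2im\cos y\,v$, so $\|\nabla p\|\lesssim\|F\|+\|v\|$. Applying (8) to each component gives $\|w\|_X\lesssim M$ for this mode.

We now sum over $k$, which gives (14). By uniqueness the resulting field is real and symmetric. The four multiplier terms therefore add up to $\mu b$, with $\mu=2i\mu_{(1,0)}$ real. Finally, (17) gives (15). ∎

## 5. Rolls, streaks and their action on the waves

We look for a steady solution $u=U+V+W$, with $V=\langle u-U\rangle$ and
$$W=\varepsilon(W_0+w),\qquad \varepsilon^2=\frac{A\nu^3}{\|\theta\|^2},\qquad \varepsilon>0.$$
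The parameter $A$ ranges over a compact interval $I\subset(0,\infty)$, to be chosen independently of $\nu$. Thus $\varepsilon\asymp\delta^5$.

The correction $w$ belongs to the set $\mathcal B$ of divergence free waves with $\|w\|_X\le\delta^{7/4}$. By (6), every $w\in\mathcal B$ satisfies
$$\|w_2\|\le\delta^{7/4},\quad \|w\|_j\lesssim\delta^{3/4-j}\ \ (j=0,1,2),\quad \|w\|_\infty\lesssim\delta^{1/4},\quad \|\nabla w\|_\infty\lesssim\delta^{-3/4}. \tag{18}$$
All limits as $\nu\to0$ below are uniform in $(w,A)\in\mathcal B\times I$.

Write $V=se+r$ with $r\cdot e=0$. For symmetric $V$, the functions $s$ and $r_2$ are odd in $y$ and even in $z$. In particular they vanish at $y=0,\pi$. Let $Q$ be the orthogonal projection of $\mathbb R^3$ onto $e^\perp$. The average of the steady equation is the system
$$-\nu\Delta r+\mathbb P(r\cdot\nabla r)=-\mathbb PQ\langle W\cdot\nabla W\rangle, \tag{19}$$
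$$-\nu\Delta s+r\cdot\nabla s+r_2\cos y=-\tfrac12\,e\cdot\langle W\cdot\nabla W\rangle. \tag{20}$$
As in (4), the component $s$ does not act on the planar flow $r$.

The limiting streak is described by
$$c_j=\frac{j}{(2j^2+1)^2},\qquad g(y)=-\frac12\sum_{j\ge1}c_j\left(\frac{\sin(2j+1)y}{(2j+1)^2+2}+\frac{\sin(2j-1)y}{(2j-1)^2+2}\right).$$
Since $[\sin ny/\sin y]=1$ for odd $n>0$,
$$\gamma:=-\Big[\frac{g}{\sin y}\Big]=\frac12\sum_{j\ge1}c_j\left(\frac1{(2j+1)^2+2}+\frac1{(2j-1)^2+2}\right)>0. \tag{21}$$

**Lemma 6.** *For $(w,A)\in\mathcal B\times I$, the system (19)–(20) has a solution $(r,s)\in\mathcal H^1\times\mathcal H^3$ with $V$ symmetric and divergence free. It depends continuously on $(w,A)$, and*
$$r=A\nu^2\big(r_*+o(1)\big)\ \text{ in }\mathcal H^1,\qquad s=A\nu\big(g(y)\cos z+o(1)\big)\ \text{ in }\mathcal H^3,$$
*for a fixed field $r_*\neq0$. For fixed $\nu$, the field $r$ is bounded in $\mathcal H^2$.*

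**Proof.** Put $\theta_j=\operatorname{Im}(\theta e^{ix_j})$, so that $W_0=(\theta_3,b_2,\theta_1)$. Then
$$W_0\cdot\nabla W_0=\big(\theta_1\partial_3\theta_3,\ 0,\ \theta_3\partial_1\theta_1\big)+\big(\partial_y(b_2\theta_3),\ \theta_3\cos x_1+\theta_1\cos x_3,\ \partial_y(b_2\theta_1)\big).$$
The average of the first vector is $\frac12|\theta|^2\sin z\,n$, where $n=(1,0,-1)$. The second vector is $O(\delta^{-1/2})$ in $\mathcal H^{-1}$.

The terms of $(W_0+w)\cdot\nabla(W_0+w)$ that contain $w$ are divergences of tensors. By (18) these tensors have norm $\lesssim(\|W_0\|_\infty+\|w\|_\infty)\|w\|\lesssim\delta^{-1/4}$. Lemma 4(e) therefore gives
$$\langle W\cdot\nabla W\rangle=A\nu^3\big(\tfrac12\Xi\sin z\,n+o(1)\big)\quad\text{in }\mathcal H^{-1}. \tag{22}$$

The same formula and Lemma 4(a) give $\|W_0\cdot\nabla W_0\|_1\lesssim\delta^{-5/2}$. By (18) the terms containing $w$ are $O(\delta^{-9/4})$ in $\mathcal H^1$. Hence
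$$\varepsilon\|W_0\cdot\nabla W_0\|_1\lesssim\delta^{5/2},\qquad \|W\cdot\nabla W\|_1\lesssim\nu^{5/2}. \tag{23}$$

Symmetric fields have mean zero, so we may invert $\Delta$. Since $\|r\cdot\nabla r\|\lesssim\|r\|_1^2$, equation (19) is solved by contraction in the ball $\|r\|_1\le\nu^{3/2}$, among symmetric divergence free fields with $\partial_er=0$ and $r\cdot e=0$. By (22), the asserted expansion holds with
$$-\Delta r_*=-\tfrac12\mathbb P(\Xi\sin z\,n).$$
The bound in $\mathcal H^2$ follows from (19) and (23).

Applying $\mathcal C$ to the equation for $r_*$ gives
$$\Delta^2r_{*,2}=-\Xi'\cos z=4\cos z\sum_{j\ge1}j\sin2jy .$$
Since $-\Delta(\sin2jy\cos z)=(4j^2+2)\sin2jy\cos z$, we find
$$r_{*,2}=\cos z\sum_{j\ge1}c_j\sin2jy.$$

In (20) we have $\|r\cdot\nabla s\|_1\lesssim\nu^2\|s\|_3$, so this equation is solved in $\mathcal H^3$ by a Neumann series. By (23) its right-hand side is $o(\nu^2)$ in $\mathcal H^1$. Thus $s/(A\nu)$ converges in $\mathcal H^3$ to $\Delta^{-1}(r_{*,2}\cos y)=g(y)\cos z$. Continuity in $(w,A)$ follows from the two contractions. ∎

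We next compute the action of the streak on the waves. Let $B(u,v)=u\cdot\nabla v+v\cdot\nabla u$.

**Lemma 7.** *For the streak of Lemma 6,*
$$\|B(se,W_0)\|_1\lesssim\delta^{5/2},\qquad \ell\big(B(se,W_0)\big)=-\gamma A\nu+o(\nu).$$

**Proof.** We have $B(se,W_0)=s\,\partial_eW_0+(W_0\cdot\nabla s)e$. In this expression $\theta$ is multiplied only by $s$ or $\partial_zs$. By (7), $\|s/\sin y\|_2\lesssim\nu$. The first estimate thus follows from (6) and the bound $\|\sin y\,\theta\|_1\lesssim\delta^{-1/2}$.

Write $s=\sum_n\sigma_n(y)e^{inz}$. The mode $(1,0)$ of $B(se,W_0)$ has two sources: $\sigma_1$ paired with the mode $(0,1)$ of $W_0$, and $\sigma_0$ paired with its mode $(1,0)$. Multiplied by $2i$, its first two components are
$$\sigma_1'+2i\theta\sigma_1+\sigma_0'\qquad\text{and}\qquad i\sigma_1+i\sigma_0.$$
Hence
$$\ell\big(B(se,W_0)\big)=\big[\chi\big(i\sigma_1+i\sigma_1''-2(\theta\sigma_1)'\big)\big]+i\big[\chi(\sigma_0+\sigma_0'')\big].$$
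The last term is $o(\nu)$, by Lemma 4(d) and because $\|\sigma_0\|_3=o(\nu)$.

Put $\sigma_1=h\sin y$. The function $h$ is even, and $\|h\|_2\lesssim\nu$. By (10),
$$\theta\sigma_1=ih\cos y-i\nu h(\theta''-\theta).$$
We also have the identity
$$\sigma_1+\sigma_1''-2(h\cos y)'=(h''+2h)\sin y.$$
Therefore
$$\ell\big(B(se,W_0)\big)=\big[i\chi\sin y\,(h''+2h)\big]-2i\nu\big[\chi'h(\theta''-\theta)\big]+o(\nu). \tag{24}$$

Since $i\chi\sin y=1+\nu(\chi''-2\chi)$, the first term equals $2[h]+O(\delta^{1/2}\nu)$.

In the second term, Lemma 4(a)–(c) allows us to write $\theta''-\theta=-\chi''\cos y+E$, with $\|E\|\lesssim\delta^{-1/2}$. The contribution of $E$ is at most $C\nu\|\chi'\|\|E\|\|h\|_\infty\lesssim\delta\nu$. What remains is a constant multiple of
$$\nu\big[\chi'\chi''h\cos y\big]=-\frac\nu2\big[(\chi')^2(h\cos y)'\big].$$
The function $(h\cos y)'$ is odd and belongs to $H^1$, so $|(h\cos y)'|\lesssim|\sin y|^{1/2}\|h\|_2$. By Hölder's inequality the last expression is bounded by
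$$C\nu\,\|\chi'\|^{3/2}\|\sin y\,\chi'\|^{1/2}\|h\|_2\lesssim\delta^{1/2}\nu.$$

Thus (24) equals $2[h]+o(\nu)$. By Lemma 6, $\sigma_1=A\nu(g/2+o(1))$ in $H^3$. By (7) and (21), $2[h]=-\gamma A\nu+o(\nu)$. ∎

## 6. Existence of self-sustained steady states

Write $f_\sharp=f-\langle f\rangle$. Subtract from the steady equation its average, divide by $\varepsilon$, and use (12). The remaining equation is
$$\mathbb P(Lw+F)=0,\qquad F=\nu b+B(se,W_0)+\varepsilon(W_0\cdot\nabla W_0)_\sharp+R, \tag{25}$$
where
$$R=B(se,w)+B(r,W_0+w)+\varepsilon\big(B(W_0,w)+w\cdot\nabla w\big)_\sharp .$$
Here $(r,s)$ is given by Lemma 6, so $F$ is a wave which depends on $(w,A)$.

**Lemma 8.** *One has $\|R\|\lesssim\delta^{15/4}$ and $\|R^{(1,0)}\|\lesssim\delta^{19/4}$.*

**Proof.** We use (6), (7), (18) and Lemma 4, together with $\|s\|_3\lesssim\delta^3$, $\|r\|_1\lesssim\delta^6$ and $\varepsilon\lesssim\delta^5$. A subscript $h$ refers to the directions $x_1,x_3$.

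Put $H=s/\sin y$. Then $\|H\|_\infty+\|\nabla H\|_\infty+\|\partial_ys\|_\infty\lesssim\delta^3$, and
$$B(se,w)=H\sin y\,\partial_ew+\big(w_2\,\partial_ys+\sin y\;w_h\cdot\nabla_hH\big)e.$$
Hence $\|B(se,w)\|\lesssim\delta^3\|w\|_X\le\delta^{19/4}$.

For the rolls,
$$\|B(r,W_0)\|\lesssim\|r\|_\infty\|W_0\|+\Big\|\frac{r_2}{\sin y}\Big\|\,\|\sin y\,\theta'\|_\infty+\|W_0\|_\infty\|r\|_1\lesssim\delta^5,$$
$$\|B(r,w)\|\lesssim\|r\|_1\|w\|_1\lesssim\delta^{23/4}.$$

For the interactions between waves,
$$\varepsilon\|w\cdot\nabla w\|\lesssim\varepsilon\|w\|_\infty\|w\|_1\lesssim\delta^5,$$
$$\varepsilon\|w\cdot\nabla W_0\|\lesssim\varepsilon\big(\|w_2\|\,\|\theta'\|_\infty+\|w\|\,\|W_0\|_\infty\big)\lesssim\delta^{19/4},$$
$$\varepsilon\|b_2\,\partial_yw\|\lesssim\varepsilon\|w\|_1\lesssim\delta^{19/4}.$$

The only remaining term is $\varepsilon\,W_{0,h}\cdot\nabla_hw$. Its norm is at most $C\varepsilon\|W_0\|_\infty\|w\|_1\lesssim\delta^{15/4}$. Its mode $(1,0)$ involves only the modes $|k|\le2$ of $w$, and is therefore at most $C\varepsilon\|W_0\|_\infty\|w\|\lesssim\delta^{19/4}$. ∎

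**Proof of Theorem 2(ii).** With $c_0$ and $C_0$ from Lemma 4(d), choose
$$I=[A_-,A_+],\qquad A_-=\frac{c_0}{2\gamma},\qquad A_+=\frac{2C_0}{\gamma}.$$
For $(w,A)\in\mathcal B\times I$, let $(\tilde w,\mu)$ be the solution of $\mathbb P(L\tilde w+F)=\mu b$ given by Lemma 5.

*Invariance of $\mathcal B$.* By Lemma 7 and (23), $\|F-R\|_1\lesssim\delta^{5/2}$. Apply the second bound in (14) to $F-R$ and the first to $R$. For small $\nu$ this gives
$$\|\tilde w\|_X\lesssim\delta^{-1/2}\delta^{5/2}+\delta^{-3/2}\delta^{15/4}\lesssim\delta^2,\qquad\text{so that}\qquad \|\tilde w\|_X\le\tfrac12\delta^{7/4}. \tag{26}$$

*Sign of the multiplier.* The field $W_0\cdot\nabla W_0$ contains only modes with $k_1+k_3$ even, so it does not contribute to $\ell(F)$. By (13) and Lemma 8, $|\ell(R)|\lesssim\delta^{13/4}=o(\nu)$. Lemma 7, (15) and (26) now yield
$$\mu[\chi]=\nu\big([\chi]-\gamma A+o(1)\big). \tag{27}$$
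For small $\nu$ we therefore have, for all $w\in\mathcal B$,
$$\mu>0\ \text{ when }A=A_-,\qquad \mu<0\ \text{ when }A=A_+. \tag{28}$$

*Fixed point.* Fix such a $\nu$. Let $\Pi$ be the nearest point projection of $\mathbb R$ onto $I$, and define
$$T(w,A)=\big(\tilde w,\ \Pi(A+\mu)\big).$$
The set $\mathcal B\times I$ is closed, bounded and convex in $\mathcal H^2\times\mathbb R$. By (26) and Lemmas 5 and 6, $T$ maps it continuously into itself.

Since $r$ is bounded in $\mathcal H^2$, the field $F$ is bounded in $\mathcal H^1$. The equation for $\tilde w$ then shows that $\tilde w$ is bounded in $\mathcal H^3$. Hence $T$ is compact, and Schauder's theorem provides a fixed point $(w,A)$.

By (28), $A$ is not an endpoint of $I$, and so $\mu=0$. Thus (19), (20) and (25) hold, and $u=U+se+r+W$ is a steady solution of (1). It belongs to $H^2(\mathbb T^3)$, so it is smooth by elliptic regularity.

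*Size.* The estimates for $s$ and $r$ in (3) follow from Lemma 6. By Lemma 4 and (18),
$$\|W\|_{L^2}\asymp\varepsilon\delta^{-1/2}\asymp\nu^{3/2},\qquad \|W\|_{H^1}\lesssim\varepsilon\delta^{-3/2}\lesssim\nu^{7/6}.$$
This completes (3), and shows that $u\ne U$. ∎

**Remark 1.** The proof gives the leading term of the solution:
$$u=U+\frac{[\chi]}{\gamma}\,\nu\,g(x_2)\cos(x_1-x_3)\,e+o(\nu)\quad\text{in }H^1 .$$
Translations in $x_1$ and $x_3$ produce a two-parameter family of steady states.

**Remark 2.** The phenomenon is not confined to the exactly cubic box. Take the periods in $x_1$ and $x_3$ equal to $2\pi/\kappa$, with $\kappa>1$, and the laminar flow $\kappa^{-1}U$. The proof of part (i) still gives linear stability at all Reynolds numbers.

Multiplying $x_1,x_3,u_1,u_3$ by $\kappa$ brings the problem back to $\mathbb T^3$. The only changes are that $\Delta$ becomes $\partial_y^2+\kappa^2(\partial_1^2+\partial_3^2)$ and $\nabla p$ becomes $(\kappa^2\partial_1p,\partial_2p,\kappa^2\partial_3p)$. The new Laplacian and projection respect the symmetries, and depend continuously on $\kappa$ in operator norm between the spaces $\mathcal H^j$.

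Fix $\nu\le\nu_0$ and replace $\nu b$ by $LW_0$ in (25). For $\kappa$ near $1$ the map $T$ is then defined and compact, and $(\tilde w,\mu)$ is uniformly close to its value at $\kappa=1$. The margins in (26) and (27) show that the fixed point argument still applies. So non-laminar steady states also exist on all boxes with $\kappa-1>0$ small enough, depending on $\nu$.

## 7. Conclusion

The passive component of a shear flow has led to the following information on the three-dimensional Navier–Stokes equations.

1. Marchioro's theorem is specific to two dimensions. A force in the first eigenspace of the Stokes operator may have several steady states, even when its laminar solution is linearly stable at every Reynolds number. The basin of attraction of that solution contains no $H^1$ ball about it of radius larger than $C\nu$.

2. The loss of smoothness in (4) is what drives the rolls. With viscosity it becomes a critical layer whose energy exceeds that of the underlying planar wave by a factor of order $\nu^{-1/3}$. The formal theory of [7, 8] associates to a streak of amplitude $a$ rolls of amplitude $a\nu$ and waves of amplitude $a^{1/2}\nu^{7/6}$. Our solutions realize these scalings with $a\asymp\nu$.

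3. The argument uses the two neutral modes $e^{ix_1}$ and $e^{ix_3}$, and the fact that the direction of the force bisects their wave vectors. It does not cover a force along a coordinate axis, nor plane Couette and pipe flows, which have no such modes to start from. We have not determined the stability of the new steady states.
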